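\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Fb}{\overline{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tG}{\widetilde{\mathcal{G}}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
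\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Sing}{SS}

\begin{document}
\title{Generalized Kuga-Satake theory over the field of definition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Background and motivation}

The Kuga-Satake construction takes the orthogonal Hodge structure $V$ of a K3 surface, lifts it from $\mr{SO}(V)$ to $\mr{GSpin}(V)$, and finds an abelian variety in the spin representation. Its arithmetic form, due to Deligne \cite{De1} and Andr\'e \cite{An2}, produces this abelian variety over a finite extension of the ground field. Patrikis has conjectured that such liftings exist for all motives, and that over a number field no extension is needed.

Let $F$ be a subfield of $\CC$, with algebraic closure $\Fb\subset\CC$ and absolute Galois group $\Gamma_F$. A \emph{motivic Galois representation} over $F$ is a homomorphism from the Tannaka group of Andr\'e's category of motives over $F$ \cite{An1} to a linear algebraic group $H$. We take coefficients in $\Qb$; any such homomorphism is defined over a number field. A surjection $\tH\to H$ is a \emph{central torus quotient} if its kernel is a central torus.

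\begin{conj}[{\cite[Conjecture 1.2]{P1}, \cite[\S4.3]{P3}}]\label{conj}
Let $F$ be a number field and $\tH\to H$ a central torus quotient. A motivic Galois representation over $F$ with values in $H$ lifts to $\tH$, provided that $F$ is totally imaginary or that a necessary parity condition on Hodge numbers holds.
\end{conj}

The main theorem of \cite{P1} (Theorem 3.2 there) proves a weakened form of this for $\mr{GSpin}_5\to\mr{SO}_5$. If the $\ell$-adic realization of a motive is a fiber of an irreducible $\mr{SO}_5$-cohomologically rigid local system on the punctured line, then it has a lift whose spin representation becomes motivic over \emph{some finite extension} $F'/F$. The same paper treats $\mr{SO}_6$ and leaves open two examples for $\mr{SO}_7$. The sequel \cite{P2} treats local systems constructed by Yun, over fields containing $\sqrt{-1}$. More recently F{\ae}rgeman \cite{Fa} has used the geometric Langlands program to show that rigid local systems on curves, for any reductive group, are of geometric origin.

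Geometric origin of a lifted local system falls short of Conjecture \ref{conj} for two reasons. First, the local system may occur in cohomology only together with a multiplicity space, so that its fibers are not visibly motives. Second, one must descend from $\Fb$ to $F$, a step that \cite{P1} expects to require the Tate conjecture. The motivic Galois group of $\Fb$ is not known to be connected. A finite-order character of this group is invisible in $\ell$-adic cohomology, but it can obstruct descent.

In this paper we obtain lifts with $F'=F$, in every rank. The first result allows any group, and replaces rigidity and the restriction on the rank by conditions on local monodromy. We state a special case; see Theorem \ref{main} and Corollary \ref{ladic} for the full statement.

\begin{thm}\label{intro1}
Let $F$ be a number field, $H$ a connected reductive group and $\tH\to H$ a central torus quotient. Let $\rho$ be a motivic $H$-local system on $U=\PP^1_F-S$. Suppose that the local monodromy is regular unipotent at some $F$-rational point of $S$, and that at all geometric points of $S$ but at most one its semisimple part has connected centralizer. Then for every $t\in U(\Fb)$ the fiber $\rho_t$ lifts to $\tH$ over $F(t)$.
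\end{thm}

The second result needs no family at all. Write $\mr{GPin}(V)\to\mr{O}(V)$ for the central extension by $\Gm$ given by the Clifford algebra. Its restriction to $\mr{SO}(V)$ is $\mr{GSpin}(V)$.

\begin{thm}\label{intro2}
Let $X$ be a smooth projective variety of pure even dimension $n$ over a number field $F$, with an action of a finite group scheme $\Gamma$ (possibly trivial). Put $V=H^n(X)^\Gamma(n/2)$. Then $\det V$ is an Artin motive, and the motivic Galois representation with values in $\mr{O}(V)$ lifts to $\mr{GPin}(V)$ over $F$ itself. The same holds for the primitive part of $V$ if $H^{n-2}(X)^\Gamma(n/2-1)$ is an Artin motive, for instance if $X$ is a surface or a complete intersection.
\end{thm}

In both theorems it is the motivic Galois representation that is lifted, so all realizations are lifted at once. Over an arbitrary $F\subset\CC$, the lift in Theorem \ref{intro2} exists exactly when the $\ell$-adic realization lifts (Theorem \ref{varieties}). We do not prove Conjecture \ref{conj} in general; Remark \ref{limits} says what is left.

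The proofs rest on Proposition \ref{key}, a motivic analogue of the fact that an unramified Brauer class on $\PP^1$ is constant. If certain residues vanish, then the lifting obstructions of two fibers differ by a class in Galois cohomology, and Tate's theorem disposes of such classes. The idea of propagating a motivic statement through a family goes back to Deligne and Andr\'e. The geometric input, Theorem \ref{roots}, follows \cite{Fa} in deducing geometric origin from a Hecke eigensheaf. Its microlocal part adapts an argument of \cite[\S20]{AGKRRV}. For Theorem \ref{intro2} we apply Proposition \ref{key} to the double point degenerations of Levine and Pandharipande \cite{LP}. Stiefel-Whitney classes of $\ell$-adic cohomology were studied through degenerations by Saito \cite{Sa}, and we use his formalism.

Here is what the results give for the motivating example of \cite{P1}. For even $d\geq4$ and $t\in\Qb$ with $t^d\neq1$, let $X_t\subset\PP^{d-1}$ be the Dwork hypersurface $\sum X_i^d=dt\prod X_i$. Let $\Gamma$ be the kernel of the product map $\mu_d^d\to\mu_d$, and let $M_t=\Prim^{d-2}(X_t)^\Gamma(d/2-1)$, an orthogonal motive of odd rank $d-1$.

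\begin{cor}\label{dwork}
The special orthogonal motive $M_t\otimes\det M_t$ has a lift to $\mr{GSpin}_{d-1}$ over $\Q(t)$.
\end{cor}

For $d=6$, \cite[Theorem 1.4]{P1} lifts the $\ell$-adic realizations over a quadratic extension of $\Q(\zeta_{24},t)$. The case $d\geq8$ is the problem raised in \cite[Example 3.7]{P1}.

\section{Motivic local systems and Hecke eigensheaves}

Degenerations produce mixed motives, so we work with Nori's category. Nori motivic sheaves have weights and the six operations, compatibly with the Betti and $\ell$-adic realizations \cite{IM,Te}. For $U$ smooth and geometrically connected over $F$, the motivic local systems on $U$ form a Tannakian category. Let $\G_U$ be its Tannaka group, extended to $\Qb$, and write $\G_F$ when $U=\operatorname{Spec}F$. A \emph{motivic $H$-local system} is a homomorphism $\G_U\to H$. We use the following facts.

\begin{itemize}
\item The maximal reductive quotient of $\G_F$ is Andr\'e's group, and its representations are the direct sums of pure motives. The kernel of $\G_F\to\Gamma_F$ is $\G_{\Fb}$. See \cite{Ar} and \cite[Chapters 9 and 10]{HMS}.
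\item There is an exact sequence $1\to K\to\G_U\to\G_F\to1$, where $K=K_U$ is the Zariski closure of the image of $\pi_1(U(\CC))$. The representations of $K$ are the subquotients of the local systems underlying motivic ones. The preimage of $\G_{\Fb}$ is $\G_{U_{\Fb}}$. See \cite{Ja,JT}.
\end{itemize}

For $A$ finite abelian or a torus, $H^2(\G,A)$ denotes the group of central extensions of $\G$ by $A$. Such an extension splits uniquely over the unipotent radical, so $H^2(\G,A)$ depends only on the reductive quotient of $\G$. In particular, our lifting problems are the same for Nori's group and for Andr\'e's.

From now on $U=\PP^1_F-S$ with $S$ finite. Each $a\in U(F)$ gives a section $s_a\colon\G_F\to\G_U$; we identify Betti fiber functors by choosing paths. A rational point $x$ of $S$, with a coordinate $z$ vanishing at $x$, also gives a section, as follows. Let $\mc{K}$ be the Kummer extension on $\Gm$, with sections $1$ and $\log z$. Let $\mc{A}$ be the union of the motivic local systems $[m]_*\Q\otimes\Sym^k\mc{K}$; it is the algebra of polynomials in $\log z$ and the $z^{\pm1/m}$. With $i$ the inclusion of $x$ and $j$ that of a punctured neighborhood, put
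\[
\psi_x(L)=H^0i^*j_*(L\otimes z^*\mc{A}).
\]
This functor is lax monoidal. Since local monodromy is quasi-unipotent, its Betti realization is the usual nearby cycles functor. So $\psi_x$ is an exact tensor functor, and it defines $s_x$. If $L$ extends over $x$, then $\psi_xL$ is the fiber at $x$. We call all these $a$ and $x$ \emph{base points over $F$}. Every $x\in S(\Fb)$ similarly gives $s_x\colon\G_{\Fb}\to\G_U$.

Write the loop around $x$ as $\gamma_x=\tau_x\exp(N_x)$ in $K(\Qb)$, with $\tau_x$ semisimple. The operators $\tau_x$ and $N_x$ come from the actions of $\mu_m$ and $d/d\log z$ on $\mc{A}$. Thus $N_x\colon\psi_xL\to\psi_xL(-1)$ is a morphism of motives. So is $\tau_x$, provided that $\tau_x^m=1$ on $\psi_xL$ and $\mu_m\subset F$. The cohomology of $i^*j_*L$ consists of the kernel and cokernel of $N_x$ on the $\tau_x$-invariant part $\psi_x^1L$.

Finite \'etale covers give a surjection from $\G_U$ to the \'etale fundamental group $\pi_1(U)$, which identifies $K/K^0$ with $\pi_1(U_{\Fb})$. The fibers and nearby cycles of these covers are Artin motives. Hence, for every base point $a$,
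\begin{equation}\label{artin}
\ker\bigl(\G_U\to\pi_1(U)\bigr)=K^0\rtimes s_a(\G_{\Fb}).
\end{equation}

We next discuss geometric origin over $\CC$. For a complex variety $T$, let $D(T)$ be the bounded algebraically constructible derived category of $\Qlb$-sheaves on $T(\CC)$. Let $D_{\mr{geo}}(T)$ be the thick subcategory generated by the $f_*\Qlb$, for $f\colon W\to T$ projective and $W$ smooth. The \emph{constituents} of a complex are the simple subquotients of its perverse cohomology sheaves. By the decomposition theorem \cite{BBD}, a complex lies in $D_{\mr{geo}}$ if and only if its constituents do. By resolution of singularities, $D_{\mr{geo}}$ is also generated by the $f_!\Qlb$ with $f$ arbitrary. It is therefore stable under pullback, $f_!$, tensor product and Verdier duality, hence under all six operations. An irreducible local system lies in $D_{\mr{geo}}$ if and only if it is generically a summand of the cohomology of a smooth projective family. All representations of $K$ lie in $D_{\mr{geo}}$.

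\begin{thm}\label{roots}
Let $E$ be an irreducible local system on $U=\PP^1_{\CC}-S$. If $E^{\otimes m}\in D_{\mr{geo}}(U)$ for some $m\geq1$, then $E\in D_{\mr{geo}}(U)$.
\end{thm}

To prove this we may assume $|S|\geq3$. The determinant of $E$ has finite order by \cite[4.2.8]{De2}. After a twist of finite order we may assume that it is trivial. The monodromy of $E^{\otimes m}$ is $\ell$-adically bounded, hence so is that of $E$. Thus $E$ is an \'etale $\mr{SL}_n$-local system, where $n$ is its rank.

Let $Y$ be the stack of rank $n$ bundles on $\PP^1$ with a reduction of the fiber at each $s\in S$ to a maximal unipotent subgroup of $\mr{GL}_n$. For $1\leq k\leq n$, consider the stack of triples $(x,\E_0\supset\E_1)$ with $x\in U$ and $\E_0/\E_1\cong\CC_x^k$. Let $q$ be the projection to $(\E_0,x)$ and $p$ the projection to $\E_1$. By an \emph{eigensheaf} we mean a complex $\Phi$, constructible on each open substack of finite type, with
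\begin{equation}\label{eigen}
q_*p^*\Phi\cong\Phi\boxtimes\textstyle\bigwedge^kE\qquad(1\leq k\leq n)
\end{equation}
up to shift. We use the same term on the other moduli stacks below.

Tamely ramified eigensheaves are constructed by means of opers in \cite{Fa}, and in positive characteristic in \cite{OAI}. We need only a weak statement, which we deduce from the unramified theory. The use of nodal curves is inspired by \cite{NY}, and that of nearby cycles by \cite{GR}.

\begin{lem}\label{exist}
There is a nonzero eigensheaf on $Y$.
\end{lem}

\begin{proof}
Glue two copies of $\PP^1$ along $S$, and choose an algebraic smoothing of this stable curve. Let $\mc{X}$ be its base change to the valuation ring $O$ of $\Omega=\overline{\CC((t))}$. A nearby fiber is topologically the double of $U(\CC)$, and it retracts onto $U(\CC)$. So $E$ extends to an irreducible \'etale $\mr{SL}_n$-local system $\hat E$ on $\mc{X}_\Omega$ whose nearby cycles on the first copy of $U$ are $E$.

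There is a nonzero $\ell$-adic eigensheaf $\hat\Phi$ for $\hat E$ on $\mr{Bun}_n(\mc{X}_\Omega)$. For $D$-modules this is the theorem of \cite{FGV,Ga}. The $\ell$-adic form follows from \cite[\S\S1--2]{GR}, as we now recall. In characteristic zero, the category of $\ell$-adic sheaves on $\mr{Bun}_{\mr{PGL}_n}$ with nilpotent singular support is equivalent to $\mr{IndCoh}_{\mr{Nilp}}$ of the stack of restricted $\mr{SL}_n$-local systems. The equivalence respects Hecke functors, and compact objects are constructible. The irreducible system $\hat E$ is a smooth point, so its skyscraper sheaf is compact. Take the corresponding sheaf and pull it back to $\mr{Bun}_n$.

Let $\mc{M}$ be the stack over $O$ of flat families of torsion-free rank $n$ sheaves on $\mc{X}$. Its generic fiber is $\mr{Bun}_n(\mc{X}_\Omega)$, and it has Hecke correspondences over the smooth locus of $\mc{X}$. The nearby cycles functor $\Psi$ over $O$ preserves constructibility and is perverse $t$-exact. It commutes with smooth pullback, proper pushforward and external products \cite[\S4]{Il}, \cite{HS}. Hence $\Psi\hat\Phi$ is an eigensheaf for $E$ on the special fiber $\mc{M}_0$.

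We claim that $\Psi\hat\Phi\neq0$. Every $\Omega$-point of $\mc{M}$ extends to an $O$-point: take a reflexive extension of the bundle to a model over some $\CC[[t^{1/r}]]$. So on a suitable smooth chart, $\hat\Phi$ has a constituent $A$ whose support $W$ has closure meeting the special fiber. Let $\zeta$ be a generic point of the special fiber of $\overline W$. Near $\zeta$, the sheaf $A$ is a shifted local system on $W$. The generic fiber of the strict localization of $\overline W$ at $\zeta$ is a nonempty finite union of spectra of algebraically closed fields, because the residue characteristic is zero and $\Omega$ contains all roots of $t$. So $(\Psi A)_\zeta\neq0$, and the claim follows by $t$-exactness.

Choose a $\CC$-point of $\mc{M}_0$ at which the stalk is nonzero. It is the kernel of a surjection $\E\oplus\E'\to\bigoplus_{s\in S}Q_s$, where $\E$ and $\E'$ are bundles on the two components and $Q_s$ is a quotient of $\E_s$ and of $\E'_s$. Fix $\E'$, the maps $\E'_s\to Q_s$, and the maps $\CC^n\cong\E_s\to Q_s$. Now let $\E$ vary in the stack $Y'$ of bundles trivialized at $S$. This defines a map $Y'\to\mc{M}_0$ compatible with Hecke modifications in $U$. By pullback we get an eigensheaf $\Phi'$ on $Y'$ with a nonzero stalk at some point $y$.

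Restrict $\Phi'$ to the orbit of $y$ under $G=\mr{GL}_n^S$, obtaining a complex $B$ on $G$ with $B_1\neq0$. Let $\mu$ be the Springer resolution of the unipotent variety of $G$. A shift of the skyscraper sheaf at $1$ is a summand of $\mu_*\Qlb$, so $R\Gamma_c(\mu^*B)\neq0$. Projecting to the flag variety, we find a maximal unipotent subgroup $N\subset G$ with $R\Gamma_c(N,B)\neq0$. The $!$-pushforward of $\Phi'$ to $Y'/N\cong Y$ is then nonzero. It is an eigensheaf by base change.
\end{proof}

Fix such an eigensheaf $\Phi$, and regard it as a complex in the classical topology. We will show that it is of geometric origin.

For $B\in D(T)$ there is a unique triangle
\[
B'\longrightarrow B\longrightarrow c(B)
\]
in $\Ind D(T)$ with $B'\in\Ind D_{\mr{geo}}(T)$ and $c(B)$ right orthogonal to $D_{\mr{geo}}(T)$. Since $B$ is compact, $c(B)=0$ if and only if $B\in D_{\mr{geo}}(T)$. If a functor and its left adjoint both preserve $D_{\mr{geo}}$, then the functor commutes with $c$. This applies to $f_*$, to $f^!$, and to tensoring with a local system of geometric origin. In particular,
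\begin{equation}\label{costalk}
i_y^!\,c(B)=0\qquad\text{for every } y\in T(\CC).
\end{equation}
The perverse $t$-structure extends to $\Ind D(T)$. It is nondegenerate, since the cohomological dimension is finite. So we may speak of the constituents of $c(B)$.

For a smooth chart $T\to Y$, put $C_T=c(\Phi|_T)$. These objects are compatible with smooth pullback. A cotangent vector to $Y$ at $\E$ is a Higgs field $\theta\in H^0(\End\E\otimes\omega(S))$ whose residues preserve the given flags. Let $\mc{N}_T\subset T^*T$ be the closed cone coming from the nilpotent $\theta$.

\begin{lem}\label{nilp}
Every constituent of $C_T$ has singular support in $\mc{N}_T$.
\end{lem}

\begin{proof}
The singular support comes from $T^*Y$, by compatibility with smooth pullback. Suppose that it contains a point $(\E,\theta)$ with $\theta$ not nilpotent. Choose $x\in U$, with local coordinate $z$, at which $\theta/dz$ has an eigenvalue $a\neq0$. Let $k$ be the algebraic multiplicity of $a$.

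Consider the stack of chains $(x,\E_0\supset\dots\supset\E_m)$ of $m$ modifications of type $k$ at the same point. Now write $q=(\E_0,x)$ and $p=\E_m$. Both maps are smooth, and $q$ is projective. Iterating \eqref{eigen} gives $q_*p^*\Phi\cong\Phi\boxtimes L$ up to shift, where $L=(\bigwedge^kE)^{\otimes m}$. This local system is a summand of $(E^{\otimes m})^{\otimes k}$, so it is of geometric origin. Let $M=T'\times U$ for a chart $T'$ of $Y$, and let $q\colon W\to M$ be the base change. Then $W$ is also a smooth chart of $Y$, by means of $p$, and
\begin{equation}\label{heckeC}
q_*C_W\cong C_{T'}\boxtimes L\quad\text{up to shift.}
\end{equation}

On the formal disc at $x$ write $\E=\E^a\oplus\E'$, where both summands are $\theta$-stable and $\E^a$ lifts the generalized $a$-eigenspace. Put $\E_j=(z-x)^{j-m}\E^a\oplus\E'$. Choose $T'$ so that this chain lifts to a point $h\in W$, and put $y=q(h)$. The field $\theta$ preserves every $\E_j$. We need two facts about covectors.

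First, $p^*\theta=q^*\eta$ at $h$, where $\eta=(\theta,\xi\,dx)$ and $\xi=\pm mka\neq0$. Indeed, for fixed $x$ the deformations of a single step are given by $H^1(\End\E_{j-1}\cap\End\E_j)$, on which the two pullbacks of $\theta$ agree. So $p^*\theta-q^*\theta$ is a multiple of $dx$. To find the multiple, move $x$ in the formula for $\E_j$, keeping $\E_m$ fixed. The derivative of $\E_0$ is represented by $\pm m\Pi/(z-x)$, where $\Pi$ is the projector onto $\E^a$. Its residue pairing with $\theta$ is $\pm mka$.

Second, $h$ is isolated among the points of $q^{-1}(y)$ at which $q^*\eta$ comes from $T^*Y$ through $p$. At such a point $q^*\eta$ vanishes on the fibers of $p$. Varying $\E_0$ with $\E_1$ fixed shows that $\theta$ preserves $\E_1$, and by induction it preserves the whole chain. Now $\E'_x$ is isolated among the $\theta$-stable subspaces of $\E_{0,x}$, since it is determined by the characteristic polynomial of $\theta$ on it. The same holds at each later step.

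By assumption $C_W$ has a constituent $A$ with $(h,q^*\eta)\in\Sing(A)$. The set of covectors on $M$ whose pullback meets $\Sing(A)$ is isotropic \cite[Proposition 8.3.11]{KS}, so it has dimension at most $\dim M$. Choose a function $f$ near $y$ with $f(y)=0$, $df(y)=\eta$ and general Hessian. The graph of $df$ then meets this set in an isolated point over $y$. By the second fact, $h$ is an isolated point of $\{d(fq)\in\Sing(A)\}$. By the index formula for vanishing cycles \cite{Gi}, \cite[\S9.5]{KS}, near $h$ the sheaf $\phi_{fq}(A)$ is supported at $h$. Its dimension is the local intersection number of the graph of $d(fq)$ with the characteristic cycle of $A$, which is positive. The suitably shifted functor $\phi_{fq}$ is $t$-exact, so the skyscraper sheaf $\delta_h$ is a constituent of $\phi_{fq}(C_W)$.

The object $\phi_{fq}(C_W)$ is supported on the closed set $Z$ where $d(fq)$ comes from $T^*Y$. By the second fact, $h$ is isolated in its fiber of $Z\to M$. After replacing $M$ by an \'etale neighborhood of $y$, we have $Z=Z_1\sqcup Z_2$ with $h\in Z_1$ and $Z_1$ finite over $M$. Accordingly $\phi_{fq}(C_W)=B_1\oplus B_2$. Finite pushforward is $t$-exact, so $\delta_y$ is a constituent of $q_*B_1$. This is a summand of $q_*\phi_{fq}(C_W)=\phi_f(q_*C_W)$. But $\phi_f(q_*C_W)$ vanishes near $y$, by \eqref{heckeC} and because $\partial f/\partial x\neq0$ there. This is a contradiction.
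\end{proof}

\begin{proof}[Proof of Theorem \ref{roots}]
We have $\dim\mc{N}_T\leq\dim T$, by the usual argument for the global nilpotent cone. In detail, a nilpotent $\theta$ strictly lowers some full flag of subbundles. Pairs consisting of a point of $T$ and such a flag are parametrized by countably many smooth varieties, on each of which the relative position to the flags at $S$ is constant. We may assume that each of them maps smoothly onto a smooth subvariety of $T$. The image in $Y$ of a tangent vector to such a variety is represented by a cocycle of endomorphisms preserving the flag, so it pairs to zero with $\theta$. Thus $\mc{N}_T$ lies in a countable union of conormal bundles.

By Lemma \ref{nilp}, only finitely many irreducible Lagrangians therefore occur in the singular supports of the constituents of $C_T$. Suppose that $C_T\neq0$. Choose one of these Lagrangians whose projection $Z\subset T$ is maximal. Remove from $T$ the other projections and the singular locus of $Z$. The perverse cohomology sheaves of $C_T$ are now shifted ind-local systems on $Z$, not all zero. Hence $i_y^!C_T\neq0$ for $y\in Z$, contradicting \eqref{costalk}.

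So $\Phi$ is of geometric origin on every chart. By \eqref{eigen} with $k=1$, so is $\Phi\boxtimes E$. Restricting to $\{y\}\times U$, where $\Phi_y\neq0$, proves the theorem.
\end{proof}

We return to $U=\PP^1_F-S$ over an arbitrary $F\subset\CC$. The following proposition is the tool for all that follows.

\begin{prop}\label{key}
Let $1\to Z\to\tG\to\G_U\to1$ be a central extension with $Z$ finite, and let $\beta$ be its class. Suppose that the following holds for all $x\in S(\Fb)$ with at most one exception:
\begin{equation}\tag{$R_x$}
\text{lifts of $\tau_x$ to $\tG$ commute with lifts of $s_x(g)$, for all $g\in\G_{\Fb}$.}
\end{equation}
Then for any two base points $a,b$ over $F$, the class $s_a^*\beta-s_b^*\beta\in H^2(\G_F,Z)$ is inflated from $H^2(\Gamma_F,Z)$.
\end{prop}

\begin{proof}
We may shrink $U$. At a new puncture $\tau_x$ maps to $1$, so $(R_x)$ holds there, and the sections attached to $a$ and $b$ are unchanged. In particular we may assume that $\pi_1(U(\CC))$ is free.

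We first split the extension over $K$. Let $\widetilde K$ be the preimage of $K$, and lift $\pi_1(U(\CC))\to K$ to $\widetilde K$. For each character $\nu$ of $Z$, choose an irreducible representation $E_\nu$ of $\widetilde K$ with central character $\nu$. It is irreducible as a local system, and $E_\nu^{\otimes|Z|}$ is a representation of $K$. By Theorem \ref{roots}, $E_\nu$ is generically a summand of the cohomology of a smooth projective family over $\CC$.

Spread this family out over an open subset of $U\times B$, with $B$ an $\Fb$-variety. Shrink $B$ so that this open subset is a locally trivial fibration over $B(\CC)$. Specializing to a point of $B(\Fb)$ gives a family over $\Fb$ whose cohomology still contains $E_\nu$. It is defined over a finite extension of $F$, and we may regard it as a family over $F$. So after shrinking $U$ again, every $E_\nu$ is the local system attached to a representation of $K$. The Zariski closure of $\pi_1(U(\CC))$ in $\widetilde K$ then meets $Z$ in a subgroup acting trivially on all the $E_\nu$, that is, trivially. This closure is the image of a splitting $\sigma\colon K\to\tG$.

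Subtract from $\beta$ the inflation of $s_a^*\beta$ to $\G_U$. This affects neither $(R_x)$ nor the existence of $\sigma$. So we may assume that $s_a$ lifts to $\tilde s_a\colon\G_F\to\tG$. For $g\in\G_U$ with lift $\tilde g$, define
\[
\chi_g(k)=\tilde g\,\sigma(g^{-1}kg)\,\tilde g^{-1}\sigma(k)^{-1}\qquad(k\in K).
\]
This is a homomorphism $K\to Z$, and it depends only on the image of $g$ in $\G_F$. Suppose that this image lies in $\G_{\Fb}$. To evaluate $\chi_g(\gamma_x)$ we may take $g\in s_x(\G_{\Fb})$, so that $g$ commutes with $\tau_x$. As $\chi_g$ kills unipotent elements,
\[
\chi_g(\gamma_x)=\chi_g(\tau_x)=[\tilde g,\sigma(\tau_x)].
\]
By hypothesis this is trivial for all $x$ but at most one. The corresponding loops generate $H_1(U(\CC))$, so $\chi_g=1$.

Put $\mc{R}=\sigma(K^0)\,\tilde s_a(\G_{\Fb})$. We claim that it is normal in $\tG=Z\,\sigma(K)\,\tilde s_a(\G_F)$. The group $\sigma(K^0)=\widetilde K^0$ is normal, and $\tilde s_a(\G_F)$ normalizes $\tilde s_a(\G_{\Fb})$. For $k\in K$ and $g\in\G_{\Fb}$, the vanishing of $\chi_{s_a(g)}$ gives
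\[
[\sigma(k),\tilde s_a(g)]=\sigma([k,s_a(g)]),
\]
and this lies in $\sigma(K^0)$ by \eqref{artin}. This proves the claim.

By \eqref{artin} again, $\mc{R}$ maps isomorphically onto the kernel of $\G_U\to\pi_1(U)$. Hence $\beta$ is inflated from $\pi_1(U)$. The composite $\G_F\xrightarrow{s_b}\G_U\to\pi_1(U)$ factors through $\Gamma_F$, so $s_b^*\beta$ is inflated from $\Gamma_F$.
\end{proof}

\section{The main result}

Fix a central torus quotient $\tH\to H$ with kernel $T$. Choose a basis of the characters of $T$, and for each of them a nonzero representation of $\tH$ on which $T$ acts by that character. The intersection $H'$ of the kernels of their determinants surjects onto $H$, and $Z=H'\cap T$ is finite.

\begin{defn}
An element $\tau\in H$ is \emph{unambiguous} if its lifts to $\tH$ commute with the lifts of every element of its centralizer.
\end{defn}

The commutator with a lift of $\tau$ is a homomorphism from the centralizer to $Z$. So $\tau$ is unambiguous if $\tau=1$, or if its centralizer is connected.

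\begin{thm}\label{main}
Let $F$ be a number field, $U=\PP^1_F-S$, and $\rho\colon\G_U\to H$ a motivic local system. Assume:
\begin{enumerate}
\item[(i)] $\rho(\tau_x)$ is unambiguous for all $x\in S(\Fb)$ with at most one exception.
\end{enumerate}
Then, for each finite extension $F'/F$, either all the fibers $\rho_t\colon\G_{F'}\to H$ with $t\in U(F')$ lift to $\tH$, or none does. All of them lift if we assume in addition:
\begin{enumerate}
\item[(ii)] for some $x\in S(F)$, the field $F$ contains $\mu_m$, where $m$ is the order of $\rho(\tau_x)$, and $\tH\to H$ splits over the group $H_x$ of elements that commute with $\rho(\tau_x)$ and normalize the span of $\rho(N_x)$.
\end{enumerate}
\end{thm}

\begin{proof}
We may assume $F'=F$. Let $\beta\in H^2(\G_U,Z)$ be the pullback of $H'\to H$. Since $s_x(\G_{\Fb})$ commutes with $\tau_x$, condition (i) gives the hypothesis of Proposition \ref{key}. So for any base points $a,b$ over $F$, the class $s_a^*\beta-s_b^*\beta$ comes from $\Gamma_F$. Tate's theorem \cite[Theorem 4]{Se} says that $H^2(\Gamma_F,\Q/\Z)=0$, and hence $H^2(\Gamma_F,T)=0$. The image of $s_a^*\beta$ in $H^2(\G_F,T)$ is therefore independent of $a$. This image is the obstruction to lifting $\rho\circ s_a$ to $\tH$, which proves the first assertion. Under (ii), $\rho\circ s_x$ takes values in $H_x$, so the obstruction vanishes for $a=x$.
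\end{proof}

Suppose that the centralizer of $\rho(\tau_x)$ is connected reductive and that $\rho(N_x)$ is a regular nilpotent element of its Lie algebra. Then $H_x$ lies in a Borel subgroup of this centralizer. A central torus quotient splits over a connected solvable group, because it splits over a maximal torus and, uniquely, over the unipotent radical. So the splitting in (ii) exists. The case $\rho(\tau_x)=1$ gives Theorem \ref{intro1}.

In \cite{P1} the local system is given only $\ell$-adically, and we now pass to that setting. Fix $\Qb\subset\Qlb$. Call $\mc{F}\colon\pi_1(U)\to H(\Qlb)$ \emph{geometrically motivic} if its restriction to $\pi_1(U(\CC))$ is conjugate to the restriction of a homomorphism $\G_{U_{\Fb}}\to H$.

\begin{cor}\label{ladic}
Let $F$ be a number field. Let $\mc{F}\colon\pi_1(U)\to H(\Qlb)$ be geometrically motivic, with geometric monodromy group that is reductive and has trivial centralizer in $H$. Suppose that its local monodromies satisfy \textup{(i)} and \textup{(ii)}. Then for every $t\in U(F)$, the representation $t^*\mc{F}$ has a lift $\tilde\rho_t\colon\Gamma_F\to\tH(\Qlb)$ with the following property. For every representation $r$ of $\tH$, the composite $r\circ\tilde\rho_t$ is the $\ell$-adic realization of an Andr\'e motive over $F$.
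\end{cor}

\begin{proof}
After conjugating, $\mc{F}$ agrees on $\pi_1(U(\CC))$ with some $\bar\rho\colon\G_{U_{\Fb}}\to H$. Consider the closed subgroup of pairs $(g,h)\in\G_U\times H$ such that
\[
\bar\rho(gkg^{-1})=h\bar\rho(k)h^{-1}\qquad\text{for all }k\in K.
\]
It injects into $\G_U$, because the centralizer is trivial. It contains the graph of $\bar\rho$. Its $\Qlb$-points contain the image of $\pi_1(U)$ under the $\ell$-adic realization and $\mc{F}$. Since $\G_U/\G_{U_{\Fb}}=\Gamma_F$, it surjects onto $\G_U$. So it is the graph of a homomorphism $\rho\colon\G_U\to H$ with $\ell$-adic realization $\mc{F}$.

The image of $\rho$ normalizes a reductive group with trivial centralizer, so it is reductive. The associated motivic local systems are thus sums of pure ones, and so are their fibers. Hence $\rho_t$ factors through Andr\'e's group. By Theorem \ref{main} it lifts, and we take the $\ell$-adic realization of a lift.
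\end{proof}

\begin{eg}
Let $H=\mr{SO}_{2r+1}$, and suppose that the standard representation $V$ of $\mc{F}$ is geometrically irreducible. If $V$ underlies a motivic local system over $\Fb$, then $\G_{U_{\Fb}}$ preserves its quadratic form up to scalars. It therefore maps to $\Gm\times H$, and $\mc{F}$ is geometrically motivic. By Katz's theorem \cite[Theorem 8.4.1]{Ka}, this applies whenever $V$ is $\mr{GL}_{2r+1}$-cohomologically rigid.

For instance, let $V$ be hypergeometric, up to a quadratic twist. Its monodromies at $0$ and $\infty$ have one Jordan block for each eigenvalue. The eigenvalue $-1$ cannot occur: its block would have even size, and in an orthogonal group such blocks come in pairs. So the semisimple parts have connected centralizers, and (i) holds. Condition (ii) holds as soon as $F$ contains the eigenvalues at $0$, or those at $\infty$. Corollary \ref{ladic} then gives motivic lifts to $\mr{GSpin}_{2r+1}$ over $F$, for every $r$.
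\end{eg}

\begin{eg}
The $\mr{SO}_7$-rigid local system of \cite[Example 3.8]{P1}, whose lifting was left open there, is not $\mr{GL}_7$-rigid. It is built from the Legendre family by quadratic twists, middle convolutions by the quadratic character, and symmetric and exterior squares. These operations make sense for Nori motivic sheaves over $\Q$. The result is pure and has a single Jordan block at $\infty$, so it is geometrically irreducible. As above we get $\rho\colon\G_U\to\mr{SO}_7$. Its monodromy is unipotent at $0$ and regular unipotent at $\infty$. So every fiber $\rho_t$ lifts to $\mr{GSpin}_7$ over $\Q(t)$.
\end{eg}

We turn to the cohomology of arbitrary varieties. The families that arise here have uncontrolled local monodromy, so we must verify $(R_x)$ in another way.

An orthogonal representation $V$ of a pro-algebraic group $\G$ over $\Qb$ has Stiefel-Whitney classes. The class $w_1(V)\in H^1(\G,\mu_2)$ is $\det V$. The class $w_2(V)\in H^2(\G,\mu_2)$ is the pullback of the Clifford double cover $\widetilde{\mr{O}}(V)\to\mr{O}(V)$. Its image $\bar w_2(V)\in H^2(\G,\Gm)$ is the obstruction to lifting to $\mr{GPin}(V)$. Put
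\[
w(V)=1+w_1(V)+\bar w_2(V)\in 1+H^1(\G,\mu_2)+H^2(\G,\Gm),
\]
where the right side is an abelian group under cup product. By the computations in \cite[\S1]{Sa}, $w$ is multiplicative in orthogonal sums and trivial on hyperbolic representations $W\oplus W^\vee$. Over $\Qb$ the isometry class of $V$ depends only on its isomorphism class, and $V\perp V$ is hyperbolic. In particular $w(V)^2=1$.

Take $\G=\G_F$. Call a class \emph{Artin} if its two components come from $H^1(\Gamma_F,\mu_2)$ and $H^2(\Gamma_F,\mu_2)$. The Artin classes form a subgroup.

\begin{thm}\label{varieties}
Let $F$ be any subfield of $\CC$. Let $X/F$ be smooth and projective of pure even dimension $n$, with an action of a finite group scheme $\Gamma$, and put $V=H^n(X)^\Gamma(n/2)$. Then $w(V)$ is Artin. Consequently $\G_F\to\mr{O}(V)$ lifts to $\mr{GPin}(V)$ if and only if its $\ell$-adic realization $\Gamma_F\to\mr{O}(V)(\Qlb)$ lifts continuously. If $F$ is a number field, it always lifts.
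\end{thm}

\begin{proof}
\emph{Step 1: an additive invariant.} Let $K_0$ be the Grothendieck ring of Nori motives over $F$ with rational coefficients, and let $\LL=[\Q(-1)]$. It is a free $\Z[\LL^{\pm1}]$-module. If $M$ is pure of weight $2k$, a polarization makes $M(k)$ orthogonal, and we put $w([M])=w(M(k))$. If $M$ is pure of odd weight, we put $w([M])=1$. This defines a homomorphism on $K_0$, whose values have order at most $2$. It is invariant under Tate twists and duality.

For a mixed orthogonal motive $M$ we have $w([M])=w(M)$. Indeed, $w(M)$ can be computed on a Levi subgroup of $\G_F$, that is, on $\Gr^WM$. On both sides the pieces of weights $j$ and $-j$ cancel for $j\neq0$.

For a variety $X$, let $[X]\in K_0$ be its Euler characteristic with compact supports. If $X$ is smooth and projective of pure dimension $n$, Poincar\'e duality gives $w([X])=w([H^n(X)])$, which is trivial when $n$ is odd. In the same way $w([X/\Gamma])=w([H^n(X)^\Gamma])$. By resolution of singularities, the class of any variety is an integral combination of classes of smooth projective varieties. So it suffices to show that $w([X])$ is Artin for $X$ smooth and projective of even dimension.

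\emph{Step 2: nearby cycles.} Let $\pi\colon Y\to\PP^1$ be a projective morphism, with $Y$ smooth. Suppose that the fiber over a rational point $x$ is supported on a union $D$ of smooth divisors $D_i$ crossing normally, and put $D_I=\bigcap_{i\in I}D_i$. Define
\[
[\psi_x^1]=\sum_j(-1)^j[\psi_x^1R^j\pi_*\Q].
\]
Put $W=Y-D$. By proper base change, the cone of $R\Gamma_c(W)\to R\Gamma(W)$ is $i^*j_*R\pi_*\Q$, whose class is $(1-\LL)[\psi_x^1]$. Inclusion-exclusion gives $[R\Gamma_c(W)]=\sum_I(-1)^{|I|}[D_I]$, with $D_\emptyset=Y$. By duality, $[R\Gamma(W)]=\sum_I(-\LL)^{|I|}[D_I]$. Subtracting and cancelling $1-\LL$, we get
\begin{equation}\label{psi}
[\psi_x^1]=\sum_{I\neq\emptyset}(-1)^{|I|-1}\bigl(1+\LL+\dots+\LL^{|I|-1}\bigr)[D_I].
\end{equation}

\emph{Step 3: double point degenerations.} Consider a projective morphism $\pi\colon Y\to\PP^1_F$ with $Y$ smooth of pure dimension $n+1$. Suppose that the fiber over $0$ is a reduced union $A\cup B$ of smooth divisors meeting transversally in $D$. Let $\zeta\in\PP^1(F)$ be a regular value, and put $P=\PP(N_{D/A}\oplus\mc{O}_D)$. The \emph{double point relation} is
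\[
Y_\zeta=A+B-P.
\]
Levine and Pandharipande \cite[Theorem 1]{LP} prove that the group generated by smooth projective $F$-varieties, modulo these relations, is the algebraic cobordism ring of $F$. By Levine and Morel \cite{LM}, this is the Lazard ring, which is generated as a ring by projective spaces and Milnor hypersurfaces. Products of these have Tate motives, on which $w$ is trivial. Also $w([P])=w((1+\LL)[D])=1$. So it suffices to prove, for even $n$, that
\begin{equation}\label{relation}
w([Y_\zeta])\equiv w([A])\,w([B])\quad\text{modulo Artin classes.}
\end{equation}

Let $U$ be the set of regular values of $\pi$, and let $\mc{V}=R^n\pi_*\Q(n/2)$, an orthogonal representation of $\G_U$. Then $s_\zeta^*w(\mc{V})=w([Y_\zeta])$. The monodromy at $0$ is unipotent, because the fiber is reduced with normal crossings. In $[\psi_0^1]$ the terms of degrees $j$ and $2n-j$ are dual up to a twist. So \eqref{psi} gives
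\[
s_0^*w(\mc{V})=w([\psi_0^1])=w\bigl([A]+[B]-(1+\LL)[D]\bigr)=w([A])\,w([B]).
\]
We must therefore compare the pullbacks of $w(\mc{V})$ by $s_\zeta$ and $s_0$.

\emph{Step 4: determinants.} Divide the quadratic character $\det\mc{V}$ by the inflation of $s_\zeta^*\det\mc{V}$. The quotient is trivial on $K^0$ and on $s_\zeta(\G_F)$, so it factors through $\pi_1(U)$ by \eqref{artin}. This proves the degree one part of \eqref{relation}. By Step 3, $w_1([X])$ is Artin for every smooth projective $X$ and every ground field. We draw two consequences. Over $\Fb$ we have $w_1([X])=1$ for all $X$. And $\det\mc{V}$ itself factors through $\pi_1(U)$, so it is trivial on every $s_x(\G_{\Fb})$.

\emph{Step 5: residues.} We verify $(R_x)$ for $w_2(\mc{V})$ at every geometric puncture $x$. Let $V_-$ be the $(-1)$-eigenspace of $\tau_x$ on $\psi_x\mc{V}$. It is an orthogonal motive over $\Fb$; let $r$ be its rank. If $g\in\mr{O}(\psi_x\mc{V})$ commutes with $\tau_x$, then the commutator of their lifts to $\widetilde{\mr{O}}(\psi_x\mc{V})$ is
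\begin{equation}\label{comm}
\det(g)^r\,\det(g|V_-).
\end{equation}
To see this, write $\tau_x$ as the product of $-1$ on $V_-$ and an element of the connected center of the centralizer of $\tau_x$. By connectedness the second factor contributes nothing. The first factor lifts to $e_1\cdots e_r$, for an orthonormal basis $(e_i)$ of $V_-$. This product commutes with vectors of $V_-$ up to the sign $(-1)^{r-1}$, and with vectors of $V_-^\perp$ up to $(-1)^r$. Formula \eqref{comm} follows.

Now let $g$ come from $\G_{\Fb}$. Then $\det(g)=1$ by Step 4, and it remains to show that $w_1([V_-])=1$ over $\Fb$. Let $[\psi_x^-]$ be the alternating sum of the $(-1)$-eigenspaces of $\tau_x$ on the $\psi_xR^j\pi_*\Q$. By duality, $w_1([V_-])=w_1([\psi_x^-])$. The sum $[\psi_x^1]+[\psi_x^-]$ is the class $[\psi^1]$ for the family obtained by the base change $z=u^2$. Apply \eqref{psi} to normal crossings models of both families. It shows that $[\psi_x^-]$ is a $\Z[\LL]$-linear combination of classes of smooth projective varieties over $\Fb$. So $w_1([\psi_x^-])=1$ by Step 4.

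Proposition \ref{key} now shows that $s_\zeta^*w_2(\mc{V})-s_0^*w_2(\mc{V})$ comes from $H^2(\Gamma_F,\mu_2)$. Together with Step 4 this proves \eqref{relation}. Hence $w(V)$ is Artin.

\emph{Step 6: lifting.} Let $b\in H^2(\Gamma_F,\mu_2)$ map to $\bar w_2(V)$. If $F$ is a number field, then $b$ dies in $H^2(\Gamma_F,\Gm)$ by Tate's theorem, so the lift exists. For general $F$, suppose that the $\ell$-adic realization lifts. Then $b$ is the obstruction to extracting a square root of some continuous character $\chi\colon\Gamma_F\to\Qlb^\times$. Write $\chi=\chi_0\chi_1$, where $\chi_0$ has finite order and the image of $\chi_1$ is a free $\Z_\ell$-module of finite rank. The character $\chi_1$ has a continuous square root, so we may replace $\chi$ by $\chi_0$. Again $b$ dies in $H^2(\Gamma_F,\Gm)$. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2} and Corollary \ref{dwork}]
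For $V$ itself, this is Theorem \ref{varieties}. For an invariant ample class, the orthogonal complement of the primitive part of $V$ is $H^{n-2}(X)^\Gamma(n/2-1)$. If this is an Artin motive, then its class $w$ is Artin. So is the class of the primitive part, and Step 6 applies. In particular $\bar w_2(M_t)=0$ over $\Q(t)$. For $M$ of odd rank $N$ and a quadratic character $\chi$, we have $w_2(M\otimes\chi)=w_2(M)+\binom N2\chi\cup\chi$ by \cite[\S1]{Sa}. The class $\chi\cup\chi$ is the obstruction to a square root of $\chi$, so it dies in $H^2(\G_F,\Gm)$. Hence $\bar w_2(M_t\otimes\det M_t)=0$.
\end{proof}

\begin{rmk}\label{limits}
We close with the limits of the method. Cobordism controls only Euler characteristics. So Theorem \ref{varieties} says nothing about an arbitrary summand of $H^n(X)$, or about $H^{2k}(X)$ when $2k\neq\dim X$. For such motives Conjecture \ref{conj} remains open, even over $\Qb$.

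Nor do we treat every rigid local system. Conditions (i) and (ii) do not follow from rigidity, so Corollary \ref{ladic} does not recover every case of \cite[Theorem 3.2]{P1}. Condition (i) is used only to obtain $(R_x)$. Each commutator in $(R_x)$ is a finite-order character of $\G_{\Fb}$, so (i) could be dropped if this group were known to be connected.
\end{rmk}

\end{document}
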